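\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\def\V{\mathcal{V}}
\def\HH{\mathcal{H}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\DeclareMathOperator{\dist}{dist}

\title{Generic Transverse Homoclinic Geodesics on Analytic Hypersurfaces of Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Clarke proved that the geodesic flow on a generic real-analytic strictly convex surface in $\R^3$ has a transverse homoclinic orbit. Does this remain true in higher dimensions? We prove the following.
\begin{itemize}
\item For every $n\geq3$, a $C^\omega$ open and dense set of real-analytic, closed, strictly convex hypersurfaces of $\R^n$ carries a hyperbolic closed geodesic with a transverse homoclinic.
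\item Convexity is unnecessary. The only topological types left out are aspherical manifolds whose fundamental group has no subgroup $\Z^2$, no distorted element, and no Morse element.
\item With the same exception, the conclusion holds for a $C^\infty$ open and dense set of Riemannian metrics on any closed manifold of dimension at least two. On spheres of dimension at least three, density was previously known in the $C^2$ topology.
\end{itemize}
The main tool is a variational connecting lemma which uses neither surfaces of section nor Franks' lemma.
\end{abstract}

\section{Introduction}

A transverse homoclinic orbit to a hyperbolic closed geodesic forces the geodesic flow to contain a horseshoe \cite{KH}, and it survives small perturbations. The difficult question is whether such orbits can be created by small perturbations. For real-analytic hypersurfaces of Euclidean space, Clarke \cite{Cl} showed that they can in two situations: when there is a nonhyperbolic closed geodesic that survives generic perturbation, and when the hypersurface is a strictly convex surface in $\R^3$. He left open the case of higher-dimensional hypersurfaces all of whose closed geodesics are hyperbolic. This paper treats that case. It thereby settles the density problem for convex hypersurfaces of every dimension, and for all other hypersurfaces outside a restricted class of aspherical manifolds.

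\subsection{Main Results}

Fix $d\geq1$. Let $\V$ be the set of real-analytic functions $Q:\R^{d+2}\to\R$ for which $0$ is a regular value and $M(Q)=Q^{-1}(0)$ is nonempty, compact and connected. We give $M(Q)$ the induced metric. We give $\V$ the real-analytic topology of \cite{Cl}, in which holomorphic extensions are compared uniformly on complex neighbourhoods of compact sets. Let $\V^c\subset\V$ be the open subset on which $M(Q)$ is strictly convex, meaning that its second fundamental form is definite. Let $\V^*\subset\V$ be the subset on which the geodesic flow has a hyperbolic periodic orbit with a transverse homoclinic.

An element $\alpha$ of infinite order in a finitely generated group is \emph{distorted} if the word length of $\alpha^k$ is $o(k)$. It is \emph{Morse} if it is undistorted and every quasi-geodesic with endpoints in $\langle\alpha\rangle$ stays within a distance of $\langle\alpha\rangle$ depending only on its quasi-geodesic constants. Closed manifolds are always assumed connected and of dimension at least two.

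\begin{definition}
A closed manifold $M$ is \emph{exceptional} if it is aspherical and $\pi_1(M)$ contains no subgroup isomorphic to $\Z^2$, no distorted element, and no Morse element.
\end{definition}

A manifold with finite fundamental group is never exceptional. Neither is a manifold of dimension two or three: by the classification of surfaces and geometrisation, in the aspherical case the fundamental group either contains $\Z^2$ or is word-hyperbolic. We know of no exceptional manifold in any dimension.

\begin{theorem}\label{thm_main}
The set $\V^*$ is open, and its closure contains every $Q\in\V$ for which $M(Q)$ is not exceptional. In particular, $\V^*\cap\V^c$ is $C^\omega$ open and dense in $\V^c$ for every $d\geq1$, and $\V^*$ is $C^\omega$ open and dense in $\V$ for $d=1,2$.
\end{theorem}

The proof applies equally to perturbations of the metric.

\begin{theorem}\label{thm_metrics}
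Let $M$ be a closed manifold that is not exceptional. For a $C^\infty$ open and dense set of Riemannian metrics on $M$, the geodesic flow has a hyperbolic periodic orbit with a transverse homoclinic.
\end{theorem}

\begin{remark}
We have not been able to remove the topological hypothesis. Removing it from Theorem \ref{thm_metrics} would show that a generic metric on every closed manifold has infinitely many closed geodesics. This is stated as an open problem in \cite{CM}; see also \cite{RT}.
\end{remark}

\subsection{Main Ideas of the Proof}

Theorems \ref{thm_main} and \ref{thm_metrics} follow from two connecting results, which attach a homoclinic to a prescribed closed geodesic.

\begin{theorem}\label{thm_sc}
Let $Q_0\in\V$ with $M(Q_0)$ simply connected. There are a neighbourhood $\mathcal U$ of $Q_0$ and $L>0$ with the following property. If $Q\in\mathcal U$ and $\gamma$ is a hyperbolic prime closed geodesic on $M(Q)$ of length greater than $L$, then there is $\tilde Q\in\V$ arbitrarily close to $Q$ for which the continuation of $\gamma$ has a transverse homoclinic. The same holds for Riemannian metrics on a closed simply connected manifold, with $C^\infty$-small conformal perturbations.
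\end{theorem}

A \emph{line} is a complete geodesic that minimises length between any two of its points.

\begin{theorem}\label{thm_nsc}
Let $\gamma$ be a hyperbolic prime closed geodesic on $M=M(Q)$, and let $\tilde\gamma$ be a unit speed lift to the universal cover. Assume one of the following:
\begin{enumerate}[(a)]
\item $\gamma$ has Morse index zero and $\tilde\gamma$ is not a line;
\item $\gamma$ has Morse index zero and $M$ is not aspherical; or
\item there is a deck transformation $\beta$ such that $\beta\tilde\gamma$ is not a time-shift of $\tilde\gamma$ and
\[
\inf_{T>0}\big(\dist(\tilde\gamma(-T),\beta\tilde\gamma(T))-2T\big)>-\infty .
\]
\end{enumerate}
Then there is $\tilde Q\in\V$ arbitrarily close to $Q$ for which the continuation of $\gamma$ has a transverse homoclinic. The same holds for Riemannian metrics on a closed manifold, with $C^\infty$-small conformal perturbations.
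\end{theorem}

Both proofs start from an arbitrarily short one-parameter family of perturbations. After rescaling, the family preserves the length $\ell$ of $\gamma$. It lengthens any other geodesic at a rate comparable to the time that geodesic spends away from $\gamma$. Suppose that no member of the family has a homoclinic to $\gamma$, or a heteroclinic cycle between the two orientations of $\gamma$. Then the long closed geodesics other than the iterates of $\gamma$ all spend a long time away from $\gamma$. Their critical values therefore move very fast with the parameter, while the critical value $k\ell$ of $\gamma^k$ is stationary. This prevents the local homology of $\gamma^k$ from being cancelled within a bounded distance of the level $k\ell$.

When $M$ is simply connected, we construct coefficients on the free loop space for which everything \emph{is} cancelled within a bounded distance. This contradiction produces the required orbits, and a final perturbation makes them transverse. For Theorem \ref{thm_nsc} the free loop space is replaced by a space of paths whose endpoints slide along lifts of $\gamma$.

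\subsection{Comparison to Existing Results}

Surfaces are well understood. Density of transverse homoclinics on the two-sphere is due to Contreras and Paternain \cite{CP} in the $C^2$ topology, to Knieper and Weiss \cite{KW} in the $C^\infty$ topology, and to Clarke \cite{Cl} for analytic convex surfaces. Contreras and Oliveira \cite{CO}, extending work of Xia and Zhang \cite{XZ}, proved that every hyperbolic closed geodesic of a Kupka-Smale metric on a closed surface has a homoclinic. Together with Clarke's Kupka-Smale theorem, their result already gives the case $d=1$ of Theorem \ref{thm_main}. For analytic planar billiards, see \cite{BFLS}.

In higher dimensions, Contreras \cite{Co} proved density in the $C^2$ topology, on manifolds where a $C^2$-generic metric has infinitely many closed geodesics (see \cite{CM} for this hypothesis). His treatment of the case where all closed geodesics are hyperbolic relies on a version of Franks' lemma, and so is confined to that topology. The closest result in a finer topology is due to Contreras and Mazzucchelli \cite{CM}. They showed that a closed geodesic which is minimal in the sense of Aubry-Mather theory acquires a transverse homoclinic after a $C^\infty$-small change of metric. Such geodesics can exist only if the first Betti number is nonzero, and their existence is then a hypothesis. In particular that result does not apply to convex hypersurfaces.

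\subsection{Novel Contributions of This Paper}

The main novelty is that the geodesic in Theorem \ref{thm_sc} has arbitrary Morse index and no minimising property. The ingredients that make this possible are the comparison of speeds of critical values described above, and a uniform vanishing result valid for every simply connected closed manifold (Lemmas \ref{lem_bubble} and \ref{lem_vanishing}). For hypersurfaces there is a further difficulty, since a normal perturbation changes the metric by a multiple of the second fundamental form, which may be indefinite. Lemma \ref{lem_expanding} shows that monotonicity can still be achieved on average along geodesics.

Several ideas are borrowed. Differentiating critical values along a monotone family is Struwe's monotonicity trick \cite{St}, and monotone families also underlie Irie's closing lemma \cite{Ir}. Penalising the time spent away from $\gamma$ is used in \cite{CM}, as are higher homotopy groups, following Bangert and Hingston \cite{BH}. The tension between iterates of a hyperbolic orbit and uniform bounds in filtered homology was used to find periodic orbits in \cite{GG,CGG}. Albers, Frauenfelder and Oancea \cite{AFO} made loop space homology vanish using local systems that come from $\pi_2(M)$. Section \ref{sec_sc} uses a higher-degree analogue, in the spirit of the differential graded coefficients of \cite{BDHO}. We pass from smooth to analytic perturbations by the method of Broer and Tangerman \cite{BT}, as in \cite{Cl}.

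\subsection{Applications}

Clarke and Turaev \cite{CT} proved that, for generic $Q$ in $\V^*\cap\V^c$, the billiard inside $M(Q)$ has trajectories whose angle with the boundary tends to zero. By Theorem \ref{thm_main}, this form of Arnold diffusion is generic in all of $\V^c$, in every ambient dimension at least three.

The flows in Theorems \ref{thm_main} and \ref{thm_metrics} have positive topological entropy and exponentially many closed geodesics. In particular, a $C^\infty$-generic metric on any closed manifold that is not aspherical has infinitely many closed geodesics. Shelukhin and Zhang \cite{SZ} had proved generic infinitude under a hypothesis on the action of $\pi_1(M)$ on the higher homotopy groups.

Section \ref{sec_geometry} constructs the families of perturbations and proves a deformation lemma. Sections \ref{sec_sc} and \ref{sec_nsc} find connecting orbits in the settings of Theorems \ref{thm_sc} and \ref{thm_nsc}. Section \ref{sec_transversality} makes them transverse, and Section \ref{sec_proofs} proves the four theorems.

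\section{Geometry and Perturbations}\label{sec_geometry}

\subsection{Perturbations of the Hypersurface and of the Metric}

Let $Q\in\V$, let $g$ be the induced metric on $M=M(Q)$, and put $\nu=\nabla Q/|\nabla Q|$ and $\kappa(u)=\langle D\nu\,u,u\rangle$ for $u\in TM$. Choose a real entire function $h$ growing so fast along the positive axis that $h(|x|^2)\geq|x|-\log|Q(x)|$ for large $|x|$. Let
\[
\HH=\{e^{-h(|x|^2)}P(x): P\text{ a real polynomial}\}.
\]
Each $H\in\HH$ is entire, and $H/Q\to0$ at infinity. If $H$ tends to $0$ in a finite-dimensional subspace of $\HH$, it follows that eventually $Q+H\in\V$, and that $Q+H\to Q$ in $\V$. The hypersurface $M(Q+H)$ is then a normal graph $\{x+r_H(x)\nu(x)\}$ over $M$. Let $g^H$ be the pullback of its metric to $M$, and put $\psi_H=(H/|\nabla Q|)|_M$. Since $r_{\epsilon H}=-\epsilon\psi_H+O(\epsilon^2)$, we have
\begin{equation}\label{eq_variation}
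\frac{d}{d\epsilon}\Big|_{\epsilon=0}g^{\epsilon H}(u,u)=-2\psi_H\,\kappa(u).
\end{equation}

For an abstract closed Riemannian manifold $(M,g)$ we instead put $\HH=C^\infty(M)$, $g^H=e^{-2H}g$, $\psi_H=H$ and $\kappa(u)=g(u,u)$. Then \eqref{eq_variation} holds again. In both settings:
\begin{enumerate}
\item[(P1)] the functions $\psi_H$, $H\in\HH$, form a dense linear subspace of $C^\infty(M)$;
\item[(P2)] $\kappa(\sigma')$ does not vanish identically along any nonconstant geodesic $\sigma:\R\to M$.
\end{enumerate}
For hypersurfaces, (P1) is the Weierstrass approximation theorem, and (P2) holds because $\sigma''=-\kappa(\sigma')\nu$ and $M$ contains no straight line. Only \eqref{eq_variation}, (P1) and (P2) are used below, so we treat the two settings together.

\subsection{Expanding Families}

Geodesics have unit speed, except when regarded as points of a loop or path space. Let $\gamma$ be a hyperbolic prime closed geodesic of length $\ell$. It gives two disjoint periodic orbits $\gamma^\pm=\{\pm\gamma'(t):t\in\R\}$ of the geodesic flow $\phi^t$. Fix a complete Riemannian metric on $TM$ invariant under $u\mapsto-u$, and let $\rho(u)$ be the distance from a unit vector $u$ to $\Gamma=\gamma^+\cup\gamma^-$. There are $C_0,\eta_0>0$ such that
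\begin{gather}
\rho(\phi^tu)\leq e^{C_0|t|}\rho(u),\label{eq_gronwall}\\
\int_I\rho(\phi^tu)\,dt\leq C_0\eta\quad\text{if }\rho(\phi^tu)\leq\eta\leq\eta_0\text{ on the interval }I.\label{eq_hyperbolic}
\end{gather}
The first estimate is Gronwall's inequality. The second holds because, near a hyperbolic orbit, $\rho(\phi^tu)/\eta$ is exponentially small in the distance from $t$ to the ends of $I$ \cite{KH}. The constants can be chosen uniformly for all nearby metrics and the continuations of $\gamma$.

A \emph{connection} is a geodesic $\sigma:\R\to M$ with $\sigma'\notin\Gamma$ and $\rho(\sigma'(t))\to0$ as $t\to\pm\infty$. We say that $\gamma$ has a \emph{cycle} if there is a connection from $\gamma^+$ to $\gamma^+$, or if there are connections both from $\gamma^+$ to $\gamma^-$ and from $\gamma^-$ to $\gamma^+$.

\begin{definition}
Let $g_s$, $s\in[0,1]$, be a smooth family of metrics with a smooth family $\gamma_s$ of hyperbolic prime closed geodesics of constant length $\ell$. We call $(g_s,\gamma_s)$ an \emph{expanding family} if there are $c_1,C_1>0$ such that, for every $s$ and every geodesic segment $\sigma$ of $g_s$,
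\begin{equation}\label{eq_expanding}
\Delta_s(\sigma):=\int\tfrac12(\partial_sg_s)(\sigma',\sigma')\,dt\ \geq\ c_1\int\rho_s(\sigma')\,dt-C_1 .
\end{equation}
\end{definition}

Here $\rho_s$ is the function $\rho$ associated with $\gamma_s$. Note that $\Delta_s(\sigma)$ is the derivative with respect to $s$ of the length of the fixed curve $\sigma$.

\begin{lemma}\label{lem_expanding}
There is $H\in\HH$ with the following property. Let $\ell_s$ be the length of the continuation of $\gamma$ for $g^{sH}$, and put $\hat g_s=(\ell/\ell_s)^2g^{sH}$. For every sufficiently small $\epsilon>0$, the metrics $g_s=\hat g_{\epsilon s}$, $s\in[0,1]$, and the continuations of $\gamma$ form an expanding family.
\end{lemma}

\begin{proof}
By (P2), $\gamma$ has a point which is not a self-intersection and at which $\kappa(\gamma')\neq0$. Choose $\psi\in C^\infty(M)$ supported near this point so that $\psi\kappa$ is nonnegative along $\gamma^\pm$ and has mean $1$ there. Let $\chi_\delta:M\to[0,1]$ be smooth, equal to $1$ near $\gamma$, and supported in the $\delta$-neighbourhood of $\gamma$. For unit vectors $u$ put
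\[
q_\delta(u)=1-\frac1\ell\int_0^\ell(\chi_\delta\psi\kappa)(\phi^tu)\,dt .
\]
There is $K>0$, independent of $\delta$, such that:
\begin{enumerate}[(i)]
\item $q_\delta\geq-K\rho$ everywhere;
\item $|dq_\delta|<K$ at the points of $\Gamma$; and
\item for each $\eta>0$, $q_\delta\to1$ uniformly on $\{\rho\geq\eta\}$ as $\delta\to0$.
\end{enumerate}
For (i), note that $\chi_\delta\psi\kappa\leq\max(\psi\kappa,0)$, and that the latter function is Lipschitz with mean $1$ on $\gamma^\pm$. Statement (ii) holds because the germ of $q_\delta$ at $\Gamma$ does not depend on $\delta$. For (iii), bound $\chi_\delta$ by $\max(0,2-\dist(\cdot,\gamma)/\delta)$. The average of this bound over $0\leq t\leq\ell$ is continuous in $u$. It decreases to $0$ as $\delta\to0$ when $u\notin\Gamma$, since the geodesic then meets $\gamma$ at isolated times. Dini's theorem gives (iii).

Put $t_1=(\log2)/C_0$ and fix $0<\eta\leq\eta_0/2$ with $16KC_0\eta\leq t_1$. Then fix $\delta$ so that $q_\delta\geq3/4$ on $\{\rho\geq\eta/2\}$.

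Given $H$, let $p_s(u)=\frac12\partial_s\hat g_s(u,u)$ on the unit tangent bundle of $\hat g_s$. Let $\bar p_s$ be its average over time $\ell$ along the geodesic flow of $\hat g_s$. The continuation of $\gamma$ has constant length, so $\bar p_s=0$ on $\Gamma_s$. By \eqref{eq_variation}, $p_0=m-\psi_H\kappa$, where $m$ is the mean of $\psi_H\kappa$ on $\gamma^+$. Use (P1) to choose $\psi_H$ close to $\chi_\delta\psi$. Then $\bar p_s$ is $C^1$-close to $q_\delta$ for all small $s$, after identifying the unit tangent bundles by scaling. Hence
\begin{equation}\label{eq_pbar}
\bar p_s\geq\tfrac12\ \text{ on }\{\rho_s\geq\eta\},\qquad \bar p_s\geq-2K\rho_s\ \text{ everywhere}.
\end{equation}
On a small fixed neighbourhood of $\Gamma$, the second inequality follows from (ii) and the vanishing of $\bar p_s$ on $\Gamma_s$. Outside that neighbourhood it follows from (i).

Let $\sigma$ be a geodesic segment of $\hat g_s$, and let $\tau$ be the total time for which $\rho_s(\sigma')\geq\eta$. Consider the maximal intervals on which $\rho_s(\sigma')\leq2\eta$ and which contain a time with $\rho_s(\sigma')<\eta$. By \eqref{eq_gronwall}, each is either the whole domain or contains an interval of length $t_1$ on which $\rho_s(\sigma')\geq\eta$. There are therefore at most $1+\tau/t_1$ of them, and \eqref{eq_hyperbolic} gives
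\[
\int_{\{\rho_s(\sigma')<\eta\}}\rho_s(\sigma')\,dt\leq2C_0\eta\,(1+\tau/t_1).
\]
It follows that $\int\rho_s(\sigma')\,dt\leq\mathrm{const}\,(1+\tau)$. By \eqref{eq_pbar}, it also follows that
\[
\int\bar p_s(\sigma')\,dt\geq\frac\tau2-4KC_0\eta\,(1+\tau/t_1)\geq\frac{\tau-t_1}4 .
\]
The integrals of $p_s$ and $\bar p_s$ along $\sigma$ differ by a uniformly bounded amount. This proves \eqref{eq_expanding} for $\hat g_s$ with $s$ small. Replacing $s$ by $\epsilon s$ multiplies $\Delta_s$ by $\epsilon$.
\end{proof}

\begin{lemma}\label{lem_compactness}
Let $(g_s,\gamma_s)$ be an expanding family in which no $\gamma_s$ has a cycle, and let $K>0$.
\begin{enumerate}[(i)]
\item For every $\eta>0$ there is $\epsilon>0$ with the following property. If $\sigma$ is a geodesic segment of some $g_s$ with $\Delta_s(\sigma)\leq K$, and its initial and final velocities are within $\epsilon$ of $\gamma_s^+$, then $\rho_s(\sigma')<\eta$ throughout.
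\item The closed geodesics $\sigma$ of $g_s$ which satisfy $\Delta_s(\sigma)\leq K$ and do not cover $\gamma_s$ in either direction have bounded length, uniformly in $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq_expanding}, $\Delta_s(\sigma)\leq K$ implies $\int\rho_s(\sigma')\,dt\leq K'$ for a constant $K'$.

(i) We may take $\eta$ so small that the closed $\eta$-neighbourhoods of $\gamma_s^+$ and $\gamma_s^-$ are disjoint. Suppose that there are counterexamples $\sigma_j$ with $\epsilon\to0$ and parameters $s_j\to s$. Let $A_j\neq\emptyset$ be the set of times at which $\rho_{s_j}(\sigma_j')\geq\eta$. By \eqref{eq_gronwall}, the distance from $A_j$ to the ends of the domain tends to infinity. By \eqref{eq_gronwall} and the integral bound, $A_j$ is covered by a bounded number of unit intervals.

After passing to a subsequence, there are times $t_j^1<\dots<t_j^m$ in $A_j$ such that $t_j^{i+1}-t_j^i\to\infty$ and $A_j$ lies within a bounded distance of these times. We may also assume that $\sigma_j(t_j^i+\cdot)$ converges to a geodesic $\sigma^i$ of $g_s$. Along $\sigma^i$ the function $\rho_s$ is Lipschitz, integrable and not identically zero, so $\sigma^i$ is a connection. On each interval disjoint from $A_j$, the velocity $\sigma_j'$ stays in just one of the two $\eta$-neighbourhoods. Thus $\sigma^1$ starts at $\gamma_s^+$, each $\sigma^{i+1}$ starts where $\sigma^i$ ends, and $\sigma^m$ ends at $\gamma_s^+$. Such a chain contains a cycle, a contradiction.

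(ii) Take $\epsilon$ from (i) with $\eta=\eta_0$. If $\sigma$ is longer than $K'/\epsilon$, then after reversing it if necessary, some velocity of $\sigma$ is within $\epsilon$ of $\gamma_s^+$. Cut $\sigma$ at that point. By (i), $\rho_s(\sigma')<\eta_0$ throughout. Applying \eqref{eq_hyperbolic} to high iterates of $\sigma$ gives $\rho_s(\sigma')\equiv0$.
\end{proof}

\subsection{Deformation Along a Family}

Let $X$ be a complete Riemannian Hilbert manifold, let $a<b$, and let $(s,x)\mapsto f_s(x)$ be a continuous function on $[0,1]\times X$. Assume that on $\{a-1<f<b+1\}$ it is smooth, with $\partial_sf$ and $\nabla f_s$ bounded. Assume also the Palais-Smale condition: every sequence $(s_j,x_j)$ with $a\leq f_{s_j}(x_j)\leq b$ and $\nabla f_{s_j}(x_j)\to0$ has a convergent subsequence.

Our examples come from the square root of the energy,
\begin{equation}\label{eq_F}
F_s(c)=\Big(\int_0^1g_s(c',c')\,dt\Big)^{1/2},
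\end{equation}
on $H^1$ loops or $H^1$ paths with given endpoints. Away from $F_s=0$ these assumptions are standard \cite{Kl}. The critical points are geodesics, and the critical values are their lengths.

\begin{lemma}\label{lem_deformation}
Let $j_s:\mathcal C\to X$ be a smooth family of embeddings of a compact manifold, possibly empty, onto nondegenerate critical manifolds of $f_s$. Assume that $f_s\circ j_s$ is independent of $s$ and takes values in $(a,b)$. Let $v>0$, and suppose that $\partial_sf>v$ at every other critical point of $f_s$ with value in $[a,b]$.

Then for every neighbourhood $W$ of $\hat{\mathcal C}=\{(s,j_s(y))\}$ there is an isotopy $\Phi_s$ of $X$ with $\Phi_1=\mathrm{id}$ and $\Phi_s\circ j_1=j_s$, such that whenever $a\leq f_s(\Phi_sx)\leq b$,
\[
\frac d{ds}f_s(\Phi_sx)\geq0,\qquad\text{and}\qquad\frac d{ds}f_s(\Phi_sx)\geq v\ \text{ if }(s,\Phi_sx)\notin W .
\]
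\end{lemma}

We always run the isotopy from $s=1$ down to $s=0$. Values in $[a,b]$ then never increase, and outside $W$ they fall at speed at least $v$.

\begin{proof}
Choose a bounded smooth vector field $Y_s$, supported in $\{a<f<b\}$, with $Y_s\circ j_s=\partial_sj_s$. Put $q=\partial_sf+df_s(Y_s)$. Differentiating the identities $f_s\circ j_s=f_0\circ j_0$ and $df_s\circ j_s=0$ with respect to $s$ shows that $q$ and its $x$-derivative vanish on $\hat{\mathcal C}$. By nondegeneracy, $|\nabla f_s|$ is bounded below near $\hat{\mathcal C}$ by a multiple of the distance to $j_s(\mathcal C)$. Hence $|q|\leq\mathrm{const}\,|\nabla f_s|^2$ on an open neighbourhood $W'\subset W$ of $\hat{\mathcal C}$.

The closed set $\{a\leq f\leq b,\ q\leq v\}\setminus W'$ contains no critical point. By the Palais-Smale condition, $|\nabla f_s|$ is bounded away from zero on it. Since $q$ is bounded, for large $\lambda$ the function $q+\lambda|\nabla f_s|^2$ is nonnegative on $W'$ and at least $v$ on $\{a\leq f\leq b\}\setminus W'$. Let $\chi\geq0$ be a cutoff equal to $1$ on $[a,b]$ and supported in $(a-1,b+1)$. The bounded vector field $Y_s+\lambda\chi(f_s)\nabla f_s$ generates the required isotopy.
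\end{proof}

\section{Cycles on Simply Connected Manifolds}\label{sec_sc}

In this section $M$ is closed and simply connected, with base point $x_0$, and $\Lambda=H^1(\R/\Z,M)$.

\subsection{Uniform Vanishing on the Loop Space}

If $B$ is a topological group, pointwise multiplication on $\Omega^2B$ is homotopic to concatenation. The two operations therefore define the same Pontryagin product in homology.

\begin{lemma}\label{lem_bubble}
There are a metrisable topological group $B$, a continuous map $\xi:M\to B$ with $\xi(x_0)=1$, a field $\F$, and a homogeneous reduced class $z\in\tilde H_*(\Omega^2M;\F)$, such that $\zeta=(\Omega^2\xi)_*z$ is not nilpotent in the ring $H_*(\Omega^2B;\F)$.
\end{lemma}

\begin{proof}
Let $m\geq2$ be the least positive degree with $H_m(M;\Q)\neq0$. By the rational Hurewicz theorem there are a based map $i:S^m\to M$ and a class in $H^m(M;\Z)$ whose pullback under $i$ is nonzero. We use two facts about spheres $S^q$ of odd dimension.

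First, every integral cohomology class of degree $q$ on a finite complex has a nonzero multiple which is the pullback of the generator under a map to $S^q$ \cite{Se}. Second, let $r_x$ be the reflection in the hyperplane $x^\perp$, and let $e\in S^q$ be the base point. Consider the based maps
\[
\omega:S^q\to SO(q+1),\quad x\mapsto r_xr_e,\qquad\qquad \mathrm{ev}:SO(q+1)\to S^q,\quad A\mapsto Ae .
\]
Their composite is $x\mapsto2\langle x,e\rangle x-e$, which has degree $2$.

Suppose that $m$ is odd. Choose a based map $f:M\to S^m$ with $\deg(f\circ i)\neq0$, and put $B=SO(m+1)$ and $\xi=\omega\circ f$. Let $p$ be an odd prime not dividing $\deg(f\circ i)$, and let $\F=\F_p$. Then $\mathrm{ev}\circ\xi\circ i$ is a $p$-local equivalence of $S^m$, so it induces a ring automorphism of $H_*(\Omega^2S^m;\F_p)$. This ring is the tensor product of an exterior algebra and a polynomial algebra, and has a polynomial generator in degree $p(m-1)-2$ \cite{CLM}. Let $z$ be the image of this generator under $\Omega^2i$. The image of $\zeta$ under the ring homomorphism $(\Omega^2\mathrm{ev})_*$ is not nilpotent, so neither is $\zeta$.

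Suppose that $m$ is even. Choose a based map $f:\Sigma M\to S^{m+1}$ with $\deg(f\circ\Sigma i)\neq0$, and let $f':M\to\Omega S^{m+1}$ be its adjoint. Put $B=\Omega SO(m+2)$, $\xi=\Omega\omega\circ f'$ and $\F=\Q$. Let $z$ be the reduced Hurewicz image of $[i]\in\pi_{m-2}(\Omega^2M)$. Evaluation sends $\zeta$ to the reduced Hurewicz image of a nonzero element $n$ of $\pi_{m-2}(\Omega^3S^{m+1})=\Z$. If $m\geq4$, then $\Omega^3S^{m+1}$ is rationally $K(\Q,m-2)$, and this class is a polynomial generator of its homology. If $m=2$, the class is $[n]-[0]$ in the group ring $H_0(\Omega^3S^3;\Q)=\Q[\Z]$. In neither case is it nilpotent.
\end{proof}

Fix these data, and take all homology with coefficients in $\F$. Let $LB$ be the group of continuous free loops in $B$. For $c\in\Lambda$ write $\xi c=\xi\circ c\in LB$, and define
\[
E=\{(c,u):c\in\Lambda,\ u:[0,1]\to LB\text{ continuous},\ u(0)=1,\ u(1)=\xi c\}.
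\]
The fibres of $E\to\Lambda$ are nonempty because $\Lambda$ is connected. The group $G=\Omega(LB)$ acts freely and transitively on each fibre by pointwise right multiplication. Since $\Omega B$ is a retract of $LB$, the subgroup $\Omega^2B$ is a retract of $G$. We may thus regard $\zeta$ as a non-nilpotent element of $H_*(G)$.

A path $c_r$, $r\in[0,1]$, in $\Lambda$ transports fibres by
\begin{equation}\label{eq_transport}
(c_0,u)\longmapsto\big(c_1,\ r\mapsto(\xi c_r)(\xi c_0)^{-1}u(r)\big).
\end{equation}
This operation is continuous and $G$-equivariant. Hence every map $\Lambda\to\Lambda$ homotopic to the identity lifts to an equivariant map of $E$. Also, $E$ has a section, and so is a product with $G$, over every subset that is contractible in $\Lambda$.

Given a metric $g$, let $F$ be the function \eqref{eq_F}, and let $E^a$ be the part of $E$ over $\{F<a\}$. The groups $H_*(E^b,E^a)$ are right $H_*(G)$-modules.

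\begin{lemma}\label{lem_vanishing}
For every metric $\bar g$ on $M$ there are $N\in\mathbb N$ and $R>0$ with the following property. For every metric $g\leq\bar g$, all $a<b$, and every $x\in H_*(E^b,E^a)$, the image of $x\zeta^N$ in $H_*(E^{b+R},E^{a+R})$ is zero.
\end{lemma}

\begin{proof}
Represent $z$ as the image of a reduced homology class of a compact polyhedron $P$ under a map $y\mapsto w_y\in\Omega^2M$. We regard $w_y$ as a family of based loops $w_y(r)$, $r\in[0,1]$, which are constant for $r=0,1$. After smoothing, these loops depend continuously on $(y,r)$ in the $C^1$ topology. Cover $M$ by open balls $U_1,\dots,U_N$ so that over each $\overline U_i$ there is a smooth family of paths $p_x$ from $x$ to $x_0$. For an open set $V\subset M$, let $\Lambda_V$ and $E_V^a$ be the parts of $\Lambda$ and $E^a$ on which $c(0)\in V$. Write $H(V;a,b)=H_*(E_V^b,E_V^a)$.

We claim that there is $R_0$, depending only on $\bar g$ and these choices, such that the operator
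\[
\mathcal S:H(V;a,b)\to H(V;a+R_0,b+R_0),
\]
given by multiplication by $\zeta$ followed by inclusion, vanishes whenever $V\subset U_i$.

For $x\in\overline U_i$ and $y\in P$, consider the following closed path of loops based at $x$. Start from the constant loop and grow it along $p_x$ to $p_x*\mathrm{const}*p_x^{-1}$. Next run through the loops $p_x*w_y(r)*p_x^{-1}$. Finally undo the first stage. Each of the three pieces of these loops occupies a third of the time. By compactness, all these loops $\beta$ satisfy $F(\beta)\leq C$ for a constant $C>0$ independent of $g\leq\bar g$.

For a loop $c$ with $c(0)=x$, let $c\#\beta$ traverse $c$ during $[0,1-\theta]$ and $\beta$ during $[1-\theta,1]$, where $\theta=C/(F(c)+1+C)$ (compare \cite{GH}). Then
\[
F(c\#\beta)^2=\frac{F(c)^2}{1-\theta}+\frac{F(\beta)^2}{\theta}\leq(F(c)+1+C)^2 .
\]
Put $R_0=1+C$. Deform $c$ to $c\#\mathrm{const}$ by increasing the waiting time from $0$ to $\theta$, let $\beta$ run through the closed path above, and remove the waiting time again. This defines a closed path $c_r$, $r\in[0,1]$, in $\Lambda$. It depends continuously on $(c,y)\in\Lambda_V\times P$ and satisfies
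\[
c_0=c_1=c,\qquad c_r(0)=c(0),\qquad F(c_r)\leq F(c)+R_0 .
\]
Define $\mu:\Lambda_V\times P\to G$ by $\mu(c,y)(r)=(\xi c_0)^{-1}(\xi c_r)$. The formula
\[
(c,u,y,\tau)\longmapsto\big(c_\tau,\ r\mapsto u(r)(\xi c)^{-1}(\xi c_{\tau r})\big),\qquad\tau\in[0,1],
\]
is a homotopy of maps of pairs $(E_V^b,E_V^a)\times P\to(E_V^{b+R_0},E_V^{a+R_0})$. It joins the projection $(c,u,y)\mapsto(c,u)$ to the map $(c,u,y)\mapsto(c,u\,\mu(c,y))$.

Moreover, $\mu$ is homotopic to $(c,y)\mapsto\xi\circ w_y$. Indeed, the formula for $\mu$ is continuous on the space of all closed paths in $\Lambda$, with any base point. We may therefore retract the initial and final stages of $c_r$, which are inverse to each other. There remains the closed path $c\#(p_x*w_y(r)*p_x^{-1})$. For this path, $(\xi c_0)^{-1}(\xi c_r)$ equals $1$ outside the time interval $[1-2\theta/3,1-\theta/3]$, and on that interval it is a reparametrisation of $\xi\circ w_y(r)$. Stretching the interval to $[0,1]$ completes the homotopy.

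This last homotopy moves points of $E$ only within fibres. Hence $(c,u,y)\mapsto(c,u\,(\xi\circ w_y))$ is homotopic to the projection as a map of the above pairs. The projection kills the cross product of any class with a reduced class of $P$. This proves the claim.

Now put $V_i=U_1\cup\dots\cup U_i$. We show by induction that $\mathcal S^i$ vanishes on $H(V_i;a,b)$ for all $a<b$. The case $i=1$ is the claim. The operator $\mathcal S$ commutes, up to sign, with the maps of the Mayer-Vietoris sequence
\[
H(V_{i-1};a,b)\oplus H(U_i;a,b)\to H(V_i;a,b)\xrightarrow{\ \partial\ }H(V_{i-1}\cap U_i;a,b).
\]
For $x\in H(V_i;a,b)$ the claim gives $\partial\mathcal Sx=0$. So $\mathcal Sx$ comes from the direct sum at the shifted levels, which is killed by $\mathcal S^{i-1}$. The lemma follows with $R=NR_0$.
\end{proof}

\subsection{Existence of a Cycle}

\begin{proposition}\label{prop_sc}
Let $\bar g$ and $R$ be as in Lemma \ref{lem_vanishing}. If $(g_s,\gamma_s)$ is an expanding family with $g_s\leq\bar g$ and $\ell>R+1$, then some $\gamma_s$ has a cycle.
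\end{proposition}

\begin{proof}
Suppose not. For a large odd integer $k$ put
\[
T=k\ell,\qquad a=T-R-1,\qquad b=T+R+1,\qquad v=2R+4 .
\]
The loops $t\mapsto\gamma_s(\theta\pm Tt)$, $\theta\in\R/\ell\Z$, form two critical circles of $F_s$ at the level $T$. They are nondegenerate by hyperbolicity, so their index $\iota$ does not depend on $s$. Since $\ell>R+1$, no other iterate of $\gamma_s$ has length in $[a,b]$. At a closed geodesic $\sigma$ we have $\partial_sF_s=\Delta_s(\sigma)$. By Lemma \ref{lem_compactness}(ii), we can fix $k$ so large that $a>1$ and $\partial_sF_s>v$ at all other critical points with values in $[a,b]$. Lemma \ref{lem_deformation} therefore applies.

\emph{Local structure.} Let $S$ be the critical circle with the plus sign at $s=0$. Its normal bundle splits into the negative and positive spectral bundles $\mathcal N^-$ and $\mathcal N^+$ of the Hessian. Rotation of loops trivialises the pullback of $\mathcal N^-$ under the $k$-fold covering $\R/\Z\to S$. As $k$ is odd, $\mathcal N^-$ is orientable. In tubular coordinates $(x^-,x^+)\in\mathcal N^-\oplus\mathcal N^+$, and for small $r>0$, put
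\[
U=\{|x^-|<r,\ |x^+|<r\},\qquad Z=\{x^-=0,\ |x^+|\leq r\},\qquad\partial Z=\{x^-=0,\ |x^+|=r\}.
\]
The sets $Z$ and $\partial Z$ are closed in $\Lambda$. A contraction of $\gamma_0$ in $M$ contracts $S$ in $\Lambda$, so $E|_U\cong U\times G$. Excision and the K\"unneth formula give an isomorphism of $H_*(G)$-modules
\begin{equation}\label{eq_local}
H_*(E|_{\Lambda\setminus\partial Z},E|_{\Lambda\setminus Z})\cong H_*(U,U\setminus Z)\otimes H_*(G).
\end{equation}
By the Thom isomorphism, $H_\iota(U,U\setminus Z)\cong\F$, generated by the class $e$ of a small disc transverse to $Z$.

At $s=1$, choose a small embedded closed $\iota$-disc $D$, centred on the circle with the plus sign, on which $F_1(y)\leq T-c_2|y|^2$ for some $c_2>0$. If $\iota=0$, then $D$ is a point and $\partial D=\emptyset$. For some $\delta\in(0,1)$ we have
\[
F_0\geq T\text{ on }Z,\qquad F_0\geq T+\delta\text{ on }\partial Z,\qquad F_1\leq T-\delta\text{ on }\partial D .
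\]
Let $\Phi_s$ be given by Lemma \ref{lem_deformation} with $W=\{|F_s-T|<\delta/2\}$.

\emph{The first half of the isotopy.} We have $F_{1/2}\leq T$ on $\Phi_{1/2}(D)$. The trajectories of points of $\partial D$ never enter $W$, so $F_{1/2}\leq a$ on $\Phi_{1/2}(\partial D)$. A lift of the disc $\Phi_{1/2}(D)$ to $E$ therefore defines a class
\[
x\in H_\iota(E^{T+1},E^{T-R}),
\]
where the sublevel sets refer to $g_{1/2}$. By Lemma \ref{lem_vanishing}, $x\zeta^N$ vanishes in $H_*(E^b,E^T)$.

\emph{The second half.} Put $\Psi=\Phi_0\circ\Phi_{1/2}^{-1}$. By the choice of $v$,
\[
\Psi(\{F_{1/2}<b\})\subset\{F_0\leq T+\delta/2\}\subset\Lambda\setminus\partial Z,\qquad
\Psi(\{F_{1/2}<T\})\subset\{F_0<T\}\subset\Lambda\setminus Z .
\]
Lift $\Psi$ equivariantly to $E$ by \eqref{eq_transport}. It sends $x$ to a class $x'$ in the module \eqref{eq_local}. This class is represented by a lift of the disc $\Phi_0(D)$, and it satisfies $x'\zeta^N=0$.

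On the other hand, $F_0(\Phi_0y)\leq\max(a,T-c_2|y|^2)$ for $y\in D$. So $\Phi_0(D)$ meets $Z$ only at its centre, which lies on $S$. At that point the Hessian of $F_0$ is negative definite on the tangent space of the disc and nonnegative on that of $Z$. Since $Z$ has codimension $\iota$, the intersection is transverse. Hence $x'=\pm e\otimes[u]$ for some point $u\in G$. The class $[u]$ is invertible in $H_*(G)$, so $x'\zeta^N=\pm e\otimes[u]\zeta^N\neq0$ by Lemma \ref{lem_bubble}. This is a contradiction.
\end{proof}

\section{Cycles from Paths in the Universal Cover}\label{sec_nsc}

Let $M$ be any closed manifold, with universal cover $\tilde M$. Given an expanding family, we choose lifts $\tilde\gamma_s$ depending continuously on $s$. The index of $\gamma_s$ is independent of $s$.

\subsection{Sliding the Endpoints}

\begin{proposition}\label{prop_nsc}
Let $(g_s,\gamma_s)$ be an expanding family. Suppose that $(g_1,\gamma_1)$ satisfies condition (a) or (b) of Theorem \ref{thm_nsc}, or that $(g_0,\gamma_0)$ satisfies condition (c). Then some $\gamma_s$ has a cycle.
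\end{proposition}

\begin{proof}
Suppose not. In cases (a) and (b) put $\beta=\mathrm{id}$. For constants $T\geq2$ and $A>0$, let $T_s=T+A(1-s)$. Let $X_s$ be the space of $H^1$ paths $[0,1]\to\tilde M$ from $\tilde\gamma_s(-T_s)$ to $\beta\tilde\gamma_s(T_s)$, and put
\[
f_s=F_s-2T_s:X_s\to\R .
\]
The space $X_1$ and the function $f_1$ do not depend on $A$.

To apply Lemma \ref{lem_deformation}, we identify the spaces $X_s$ as follows. Project the paths to $M$, and take isotopies $\Theta^-_s,\Theta_s^+$ of $M$ which equal the identity at $s=0$ and follow the initial and final points respectively. Then $c(t)\mapsto\Theta^-_{(1-t)s}\Theta^+_{ts}c(t)$ identifies $X_0$ with $X_s$.

Let $\sigma$ be a nonconstant critical point of $f_s$. Let $\theta_-$ and $\theta_+$ be the angles that it makes with $\tilde\gamma_s$ at its initial point and with $\beta\tilde\gamma_s$ at its final point. The first variation formula gives
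\[
\partial_sf_s(\sigma)=\Delta_s(\sigma)+A(2-\cos\theta_--\cos\theta_+)+O(1).
\]
The last term comes from the periodic vector field $\partial_s\gamma_s$, so it is bounded independently of $A$, $T$ and $\sigma$. Since $\Delta_s(\sigma)\geq-C_1$, the inequality $\partial_sf_s(\sigma)\leq v$ bounds $\Delta_s(\sigma)$ from above, and it forces $\theta_\pm\to0$ as $A\to\infty$. Lemma \ref{lem_compactness}(i) now shows the following. Given $v,\eta>0$, if $A$ is large, then every nonconstant critical point with $\partial_sf_s\leq v$ has $\theta_\pm<\eta$, and its projection to $M$ has velocity within $\eta$ of $\gamma_s^+$ throughout.

The preimage of $\gamma_s^+$ in $T\tilde M$ is a closed one-dimensional submanifold with a tubular neighbourhood of uniform size. For small $\eta$, independently of $A$, such a critical point therefore follows a single component of this preimage. In particular, its existence implies that $\beta\tilde\gamma_s$ is a time-shift of $\tilde\gamma_s$.

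\emph{Case (c).} Here $\beta\tilde\gamma_s$ is not a time-shift of $\tilde\gamma_s$ for any $s$. By hypothesis there is $a<0$ such that $f_0>a$ for all choices of $T$ and $A$. Choose $T$ with $2T>1-a$, a point $x\in X_1$, and numbers $b>\max(f_1(x),0)$ and $v>b-a$. For large $A$, all critical points with values in $[a,b]$ have $\partial_sf_s>v$. Lemma \ref{lem_deformation} with $\mathcal C=W=\emptyset$ gives $f_0(\Phi_0x)\leq a$, a contradiction.

\emph{Cases (a) and (b).} As $\gamma_s$ is hyperbolic of index zero, all its iterates have index zero \cite{Bo}. Thus the Jacobi operator $y\mapsto-y''-\mathcal Ry$ on normal vector fields along $\tilde\gamma_s:\R\to\tilde M$ is nonnegative on $L^2$. By hyperbolicity it is also invertible on $L^2$. It follows that
\begin{equation}\label{eq_coercive}
\int\big(|y'|^2-\langle\mathcal Ry,y\rangle\big)\,dt\geq c_3\int\big(|y'|^2+|y|^2\big)\,dt
\end{equation}
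for compactly supported normal $H^1$ fields $y$, with $c_3>0$ uniform in $s$.

In Fermi coordinates, a critical point with $\partial_sf_s\leq v$ is the graph of a normal field $y$ along an arc of $\tilde\gamma_s$. This field vanishes at both ends, and $|y|+|y'|=O(\eta)$. The geodesic equation reads $y''+\mathcal Ry=O(|y|^2+|y'|^2)$. Multiply by $y$ and integrate. For small $\eta$, \eqref{eq_coercive} gives $y=0$. So for large $A$, the only critical points with $\partial_sf_s\leq v$ are the arcs
\[
x_s^p=\tilde\gamma_s|_{[-T_s,\,T_s+p]},
\]
where $p\in\ell\Z$ is zero or a period of $\tilde\gamma_s$. The set of such $p$ does not depend on $s$. We have $f_s(x_s^p)=p$, and by \eqref{eq_coercive} these arcs are nondegenerate local minima.

We now choose a compact connected set $K\subset X_1$ containing $x_1^0$. In case (a), take $T$ so large that $x_1^0$ is not minimising, and let $K$ be a path in $X_1$ from $x_1^0$ to a point with $f_1<0$. In case (b), take $T=2$. For some $m\geq2$ we have $\pi_{m-1}(X_1)\cong\pi_m(M)\neq0$, and we let $K$ be the image of an essential map $S^{m-1}\to X_1$ based at $x_1^0$. Put $a=-\frac12\min(1,\ell)$. Choose $b>\max_Kf_1$ with $b\notin\ell\Z$, then $v>b-a$, and then $A$ large.

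Only finitely many of the values $p$ lie in $[a,b]$, and they lie in $[0,b)$. Around the corresponding points $x_s^p$ take disjoint contractible closed balls $B_s^p$ of a fixed small radius. For some $\delta>0$ with all $p+\delta<b$, we have $f_s\geq p$ on $B_s^p$ and $f_s\geq p+2\delta$ on $\partial B_s^p$. Apply Lemma \ref{lem_deformation} with
\[
W=\bigcup_p\{(s,x):x\in B_s^p,\ f_s(x)<p+\delta\}.
\]
A trajectory that enters $W$ stays in the corresponding ball, because $f$ does not increase along it. A trajectory that starts in $K$ and never enters $W$ ends in $\{f_0\leq a\}$. Hence $\Phi_0(K)$ lies in the disjoint union of the closed sets $\{f_0\leq a\}$ and $B_0^p$. It is connected and contains $x_0^0$, so $\Phi_0(K)\subset B_0^0$.

In case (a) this is impossible because $\Phi_0(K)$ contains a point with $f_0<0$. In case (b) it is impossible because $B_0^0$ is contractible and $\Phi_0$ is a diffeomorphism.
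\end{proof}

\subsection{Choice of the Closed Geodesic}

\begin{lemma}\label{lem_group}
Let $(M,g)$ be a closed Riemannian manifold that is neither simply connected nor exceptional. Then some prime closed geodesic satisfies one of the conditions (a), (b), (c) of Theorem \ref{thm_nsc}.
\end{lemma}

\begin{proof}
Take a nontrivial $\alpha\in\pi_1(M)$. If $M$ is aspherical, choose $\alpha$ to be distorted, or Morse, or contained in a subgroup $\Z^2$. A shortest loop in the free homotopy class of $\alpha$ is an iterate $\gamma^j$ of a prime closed geodesic. It has index zero, and hence so does $\gamma$. Choose the lift with $\alpha\tilde\gamma(t)=\tilde\gamma(t+j\ell)$.

Suppose that (a), (b) and (c) all fail. Then $M$ is aspherical and $\tilde\gamma$ is a line, so $\alpha$ is undistorted. Let $\Pi\cong\Z$ be the group of deck transformations that act on $\tilde\gamma$ as time-shifts. If $\beta$ commutes with a nontrivial power of $\alpha$, then $\dist(\tilde\gamma(t),\beta\tilde\gamma(t))$ is periodic, so the infimum in (c) is finite. Therefore
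\begin{equation}\label{eq_centraliser}
\text{the centraliser of every nontrivial power of }\alpha\text{ lies in }\Pi .
\end{equation}
Thus $\alpha$ lies in no subgroup $\Z^2$, and it must be Morse. Equivalently, a quasi-geodesic with endpoints on $\tilde\gamma$ stays uniformly close to the arc of $\tilde\gamma$ between them \cite{Cor}.

Let $\beta\notin\Pi$, and put $o=\tilde\gamma(0)$, $p=\tilde\gamma(-T)$ and $q=\beta\tilde\gamma(T)$. Let $x$ be a point nearest to $o$ on a minimising segment $[p,q]$. Then
\[
\dist(p,q)\geq2T-\dist(o,\beta o)-2\dist(o,x).
\]
Since (c) fails, $\dist(o,x)\to\infty$ along a sequence of values of $T$. By the choice of $x$, the broken segments $[o,x]\cup[x,p]$ and $[o,x]\cup[x,q]$ are $(3,0)$-quasi-geodesics. Prepend the fixed segment $[\beta o,o]$ to the second of these. The Morse property shows that $x$ is at bounded distance both from $\tilde\gamma((-\infty,0])$ and from $\beta\tilde\gamma([0,\infty))$.

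Hence $\dist(o,\alpha^m\beta\alpha^{m'}o)$ is bounded along a sequence with $m,m'\to\infty$. The action is proper, so infinitely many of these group elements coincide. This gives $\beta\alpha^{n'}\beta^{-1}=\alpha^{-n}$ for some $n,n'>0$. Comparing stable translation lengths, we find $n=n'$.

So every element outside $\Pi$ conjugates a nontrivial power of $\alpha$ to its inverse. By \eqref{eq_centraliser}, the product of any two such elements lies in $\Pi$, so $\Pi$ has index at most two. Then $\tilde M/\Pi$ is a closed manifold of dimension at least two which is homotopy equivalent to a circle. This is impossible.
\end{proof}

\section{Transversality}\label{sec_transversality}

The Kupka-Smale theorem is not enough here, since a generic perturbation could destroy a tangential connection. We need to make the connections transverse while keeping them. The argument is of a standard type; compare \cite{Do,CP,Cl}.

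\begin{lemma}\label{lem_transversality}
Suppose that a hyperbolic prime closed geodesic $\gamma$ of $g$ has a cycle. Then some finite-dimensional subspace of $\HH$ contains arbitrarily small $H$ for which the continuation of $\gamma$ has a transverse homoclinic with respect to $g^H$.
\end{lemma}

\begin{proof}
Let $\sigma_i$ be the one or two connections of the cycle. Let $W_i^u$ and $W_i^s$ be the unstable and stable manifolds containing $\sigma_i'$, regarded as Lagrangian submanifolds of $T^*M$. We choose points $x_i=\sigma_i(t_i)$ such that:
\begin{enumerate}[(i)]
\item $\kappa(\sigma_i'(t_i))\neq0$;
\item $x_i$ is not on $\gamma$, and no connection of the cycle visits it at any other time; and
\item $W_i^u$ and $W_i^s$ are transverse to the fibre of $T^*M$ at $\sigma_i'(t_i)$.
\end{enumerate}
By (P2), condition (i) holds on a nonempty open set of times. Condition (iii) fails only on a discrete set \cite[Proposition 2.11]{Pa}. For (ii), note that a geodesic cannot coincide with a time-shift of its reverse. Also, the reverse of a connection from $\gamma^+$ to $\gamma^-$ again goes from $\gamma^+$ to $\gamma^-$. So at every intersection that (ii) excludes, the two velocities are linearly independent, and there are only countably many such intersections.

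By (iii), the local pieces of $W_i^u$ and $W_i^s$ at $\sigma_i'(t_i)$ are the graphs of differentials $dS_i^u$ and $dS_i^s$ of unit length. These depend smoothly on the metric. Let $\Sigma_i\subset M$ be a small disc through $x_i$ transverse to $\sigma_i$, with fixed coordinates $y$ centred at $x_i$. Put $D_i=(S_i^u-S_i^s)|_{\Sigma_i}$. Two unit covectors near $\sigma_i'(t_i)$ that agree on $T\Sigma_i$ are equal. Thus a critical point of $D_i$ gives a connection, and the connection is transverse if the critical point is nondegenerate.

Let $J$ assign to a metric near $g$ the first and second derivatives of the functions $D_i$ at $y=0$. Its derivative at $g$ in the direction $-2\psi\kappa$ is a continuous linear map $\dot J$ from $C^\infty(M)$ to a finite-dimensional space. We show that $\dot J$ is onto.

Take flow-box coordinates $(t,y)$ for $\nabla S_i^u$, with $\Sigma_i=\{t=0\}$. Using (i), put
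\[
\psi(t,y)=-\frac{\chi(t)P(y)}{\kappa(\nabla S_i^u(t,y))}.
\]
Here $\chi$ has integral $1$ and compact support in a short interval $(-\epsilon,0)$, and $P$ has small support and an arbitrary $2$-jet at $0$. The connections accumulate only on $\gamma$. By (ii), the support of $\psi$ therefore misses $\gamma$, and meets the connections only in one short arc of $\sigma_i$ before $x_i$. So the perturbation does not affect $dS_i^s$ near $x_i$, or $dS_i^u$ near $\sigma_i$ before the support, or the data of the other connection. Differentiating the equation $|dS_i^u|^2=1$ with respect to the metric gives
\[
\partial_t\dot S_i^u=-\psi\,\kappa(\nabla S_i^u)=\chi(t)P(y).
\]
Hence $\dot D_i=P$ near $y=0$, up to a constant. This shows that $\dot J$ is onto.

By (P1) and \eqref{eq_variation}, there is a finite-dimensional subspace of $\HH$ on which $H\mapsto J(g^H)$ is a submersion at $0$. It contains arbitrarily small $H$ for which every $D_i$ has zero gradient and nondegenerate Hessian at $y=0$. We obtain either a transverse homoclinic, or a transverse heteroclinic cycle between $\gamma^+$ and $\gamma^-$. In the second case the inclination lemma \cite{KH} gives a transverse homoclinic.
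\end{proof}

\section{Generic Existence of Hyperbolic Sets in All Dimensions}\label{sec_proofs}

\begin{proof}[Proof of Theorem \ref{thm_sc}]
Let $g_*$ be the metric of $M(Q_0)$. Take $R$ from Lemma \ref{lem_vanishing} with $\bar g=4g_*$, and put $L=R+1$. Choose $\mathcal U$ so that for $Q\in\mathcal U$ the hypersurface $M(Q)$ is a normal graph over $M(Q_0)$, with pullback metric at most $2g_*$.

Given $Q$ and $\gamma$, take the expanding family of Lemma \ref{lem_expanding}. For small $\epsilon$ it satisfies $g_s\leq\bar g$. By Proposition \ref{prop_sc}, some $\gamma_s$ has a cycle. The metric $g_s$ is a constant multiple of $g^{\epsilon sH}$, so the continuation of $\gamma$ on $M(Q+\epsilon sH)$ has a cycle. Now apply Lemma \ref{lem_transversality} to $Q+\epsilon sH$. Since $\epsilon$ is arbitrarily small, the theorem follows. The argument for metrics is identical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_nsc}]
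Argue in the same way, using Proposition \ref{prop_nsc}. In case (a), the strict inequality $\dist(\tilde\gamma(-T),\tilde\gamma(T))<2T$ holds for some $T$, and it persists for $(g_1,\gamma_1)$ when $\epsilon$ is small.
\end{proof}

To finish we need two known results.

\begin{theorem}[Clarke {\cite[Theorem 1]{Cl}}; Contreras {\cite[Theorem C]{Co}} with \cite{CP}]\label{thm_elliptic}
There is a dense residual set $\V_0\subset\V$ such that, if $Q\in\V_0$ and $M(Q)$ has a nonhyperbolic closed geodesic, then $Q\in\V^*$. The corresponding statement holds for a $C^\infty$-residual set of Riemannian metrics on any closed manifold.
\end{theorem}

\begin{theorem}[\cite{GM,VS,Hi,Ra}]\label{thm_infinite}
A closed simply connected Riemannian manifold all of whose closed geodesics are hyperbolic has infinitely many geometrically distinct closed geodesics.
\end{theorem}

In Theorem \ref{thm_infinite}, the case where the rational cohomology ring needs at least two generators is due to Gromoll and Meyer and to Vigu\'e-Poirrier and Sullivan. The remaining case is due to Hingston and Rademacher.

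\begin{proof}[Proof of Theorems \ref{thm_main} and \ref{thm_metrics}]
Transverse homoclinics persist under $C^1$-small changes of the vector field, which gives openness in both theorems.

Let $Q\in\V$ with $M(Q)$ not exceptional. A small perturbation does not change the diffeomorphism type, so we may assume that $Q\in\V_0$. If $M(Q)$ has a nonhyperbolic closed geodesic, then $Q\in\V^*$ by Theorem \ref{thm_elliptic}. Assume therefore that every closed geodesic is hyperbolic.

Suppose that $M(Q)$ is simply connected. All closed geodesics are nondegenerate, so only finitely many geometrically distinct ones have length below any given bound. By Theorem \ref{thm_infinite}, there are prime closed geodesics of arbitrarily large length. Theorem \ref{thm_sc}, with $Q_0=Q$, shows that $Q$ lies in the closure of $\V^*$.

If $M(Q)$ is not simply connected, the same conclusion follows from Lemma \ref{lem_group} and Theorem \ref{thm_nsc}.

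A strictly convex closed hypersurface is a sphere, and there are no exceptional manifolds of dimension two or three. This completes the proof of Theorem \ref{thm_main}. Theorem \ref{thm_metrics} follows in the same way from the statements for metrics in Theorems \ref{thm_sc}, \ref{thm_nsc} and \ref{thm_elliptic}.
\end{proof}

\end{document}
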